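\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}} \def\R{\mathbb{R}}
\def\SL{\mathrm{SL}} \def\GL{\mathrm{GL}} \def\M{\mathrm{M}}
\def\cL{\mathcal{L}} \def\cR{\mathcal{R}} \def\cD{\mathcal{D}}
\def\cH{\mathcal{H}} \def\cJ{\mathcal{J}} \def\cB{\mathcal{B}}
\def\sC{\mathsf{C}} \def\sN{\mathsf{N}} \def\g{\mathfrak{g}}
\def\eps{\varepsilon} \def\bt{\mathbf{t}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[A uniform power saving for integral matrices]{Counting integral matrices with a given characteristic polynomial: a uniform power saving}
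\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every monic integral polynomial $P$ of degree $n$, we obtain an asymptotic formula with a power saving for the number of integral matrices of norm at most $T$ with characteristic polynomial $P$. The polynomial may be reducible and may have repeated roots. The saving is uniform in $P$ once $T$ exceeds the $(1+\eps)$-th power of the largest root. The proof uses effective equidistribution of translates of the centralizer of a regular unipotent element, which we establish in all dimensions by an entropy argument.

We also prove the sharp uniform upper bound $O_n(T^{n(n-1)/2}(\log 2T)^{n-1})$, which confirms a conjecture of Habegger, Ostafe and Shparlinski.
\end{abstract}

\maketitle

\section{Introduction}

Let $P\in\Z[x]$ be monic of degree $n\ge2$, not necessarily irreducible. Write $V_P$ for the set of real $n\times n$ matrices with characteristic polynomial $P$, and $B_T$ for the closed ball of radius $T$ about $0$ in the norm $\|(x_{ij})\|=(\sum x_{ij}^2)^{1/2}$. Put
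\[
N_P(T)=\#(V_P\cap\M_n(\Z)\cap B_T),\qquad m=n(n-1)/2 .
\]
Let $\ell$ be the number of irreducible factors of $P$ over $\Q$, counted with multiplicity, and let $\rho=\max\{1,|\alpha|:P(\alpha)=0\}$. Note that $N_P(T)=0$ for $1\le T<\rho$.

\begin{theo}[Eskin, Mozes and Shah \cite{EMS}]\label{thm:EMS}
If $P$ is irreducible, then $N_P(T)\sim C_PT^m$ as $T\to\infty$, for some $C_P>0$.
\end{theo}

Shah \cite{Sh} gave a second proof, by way of polynomial trajectories, and computed $C_P$. Both proofs rest on Ratner's measure classification and give no rate. Our main result supplies a rate, removes the hypothesis on $P$, and allows $P$ to vary with $T$.

\begin{theo}\label{thm:main}
There is an absolute constant $A_0$ with the following property. Put $\delta=n^{-A_0\ell}$. For every $P$ there is a real polynomial $q_P$ of degree at most $\ell-1$ such that, for all $\eps>0$ and all $T\ge\rho$,
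\[
N_P(T)=T^m\Bigl(q_P(\log T)+O_{n,\eps}\bigl(\rho^{\eps}(T/\rho)^{-\delta}\bigr)\Bigr).
\]
\end{theo}

\begin{coro}\label{cor:irred}
If $P$ is irreducible and $T\ge\rho$, then with $\delta=n^{-A_0}$,
\[
N_P(T)=C_PT^m\bigl(1+O_{n,\eps}(\rho^\eps(T/\rho)^{-\delta})\bigr).
\]
Thus Theorem~\ref{thm:EMS} holds uniformly for $T\ge\rho^{1+\eps}$, and $P$ is the characteristic polynomial of an integral matrix of norm $O_{n,\eps}(\rho^{1+\eps})$.
\end{coro}

The exponent $1$ in this range cannot be lowered, since there are no matrices to count below $\rho$. Along the way we prove the following.

\begin{theo}\label{thm:upper}
For all $P$ and all $T\ge1$ we have $N_P(T)\ll_n T^m(\log 2T)^{n-1}$.
\end{theo}

A power saving in Theorem~\ref{thm:EMS} was known for $n=2$, where $V_P$ is a symmetric variety (see \cite{BO}). Sarkar \cite{Sa} obtained one for each fixed irreducible cubic with real roots, using the effective Ratner theorem of \cite{LMWY}. For fixed reducible $P$, the leading term was found by Shapira and Zheng \cite{SZ} for distinct rational roots, by Zhang \cite{Zh} and Cai and Deng \cite{CD} for squarefree $P$, and by Luo, Song and Zeng \cite{LSZ} in general. These results carry no power saving. They show that $q_P$ has degree exactly $\ell-1$, and they determine its leading coefficient.

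Habegger, Ostafe and Shparlinski \cite[Conjecture~1.1]{HOS} conjectured that $N_P(T)\le T^{m+o(1)}$ uniformly in $P$. Partial results for general $n$ are in \cite{HOS,BGS}, and Habegger \cite{Ha} proved the bound $O(T^3(\log T)^6)$ for $n=3$. Theorem~\ref{thm:upper} proves the conjecture. By \cite{SZ}, its power of the logarithm is attained by $P=x(x-1)\cdots(x-n+1)$.

\begin{rem}
Our $\delta$ is small, and we do not determine the best exponent. The implied constants in Corollary~\ref{cor:irred}, and in Theorem~\ref{thm:main} for reducible $P$, are ineffective because we use the Brauer--Siegel theorem.
\end{rem}

The role of polynomial trajectories in \cite{Sh} is played here by the next theorem. Let $\cL$ be the space of lattices of covolume one in $\R^n$, and $\mu$ its invariant probability measure. Let $\hgt(\Lambda)$ be the maximum of $1$ and the reciprocal of the length of a shortest nonzero vector of $\Lambda$. Write $\|\varphi\|$ for the sum of the supremum norm and the Lipschitz constant of a function $\varphi$ on $\cL$. Put $\sN=\sum_iE_{i,i+1}$ and
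\[
z(t)=\exp\Bigl(\sum_{j=1}^{n-1}t_j\sN^j\Bigr),\qquad
a_R=\diag\bigl(R^{\frac{n-1}2},R^{\frac{n-3}2},\dots,R^{\frac{1-n}2}\bigr).
\]

\begin{theo}\label{thm:equi}
There is $c\ge n^{-O(1)}$ such that for all $\Lambda\in\cL$, $R\ge1$ and bounded Lipschitz $\varphi$,
\[
\Bigl|\int_{[0,1]^{n-1}}\varphi(a_Rz(t)\Lambda)\,dt-\int\varphi\,d\mu\Bigr|\ll_n\|\varphi\|\hgt(\Lambda)R^{-c}.
\]
\end{theo}

Its proof follows the general plan of \cite{LMW,LMWY}: one shows that the measure has nearly full dimension, and concludes with the spectral gap, here as in Venkatesh \cite{Ve}. Linearizing one scale at a time and using submodularity are ideas from the work of B\'enard and He \cite{BH} and of Lin \cite{Li}. The new point is that the group $\{z(t)\}$ contains the highest root group. Because of this, elementary entropy inequalities already force a gain in dimension, and we need neither a supercritical projection theorem nor a closing lemma.

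We pass from counting to equidistribution by the method of \cite{DRS}. The approximation of translated tori by the centralizer of a regular unipotent element appears in \cite{Sa}. In companion matrix coordinates it works in every dimension for the translates that we need. For reducible $P$ we truncate, in the manner of Arthur \cite{Ar}, according to the covolumes of the invariant subspaces. The polynomial $q_P$ is then found by comparing two values of $T$.

\section{Reduction to a question on the space of lattices}

\subsection{Conventions.}
Implied constants depend only on $n$ and on $\eps$, which is small and may change from line to line. The letters $A$ and $c$ denote positive exponents, also changing from line to line, with $A,1/c\le n^{O(1)}$. They never depend on $A_0$.

Put $G=\{g\in\GL_n(\R):\det g=\pm1\}$, so that $\cL=G/\GL_n(\Z)$. The metric on $\cL$ comes from a right invariant metric on $\SL_n(\R)$. Every $\Lambda\in\cL$ has a basis whose lengths have bounded product. This gives the following standard facts.
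\begin{itemize}
\item[(L1)] $\Lambda=g\Z^n$ with $\|g\|\|g^{-1}\|\ll\hgt(\Lambda)^n$. The injectivity radius at $\Lambda$, and the covolumes of its nonzero sublattices, are $\gg\hgt(\Lambda)^{-n}$.
\item[(L2)] For $\tau\ge1$, there are $O((\tau\hgt(\Lambda))^A)$ subspaces that meet $\Lambda$ in a lattice of covolume at most $\tau$.
\item[(L3)] If $r$ exceeds a large multiple of $\hgt(\Lambda)^n$, a nonzero polynomial of degree at most $n$ is nonzero at $\gg r^n$ points of $\Lambda$ of length at most $r$.
\end{itemize}
We also use the Remez inequality \cite{BG}: if $F$ is a polynomial of degree $d$ on a fixed ball, the set where $|F|<\theta\sup|F|$ has measure $O(\theta^{1/d})$.

\subsection{Varying the lattice.}
Let $V_P(\Lambda)=\{X\in V_P:X\Lambda\subset\Lambda\}$ and $N_P(\Lambda,T)=\#(V_P(\Lambda)\cap B_T)$. Theorem~\ref{thm:main} is the case $\Lambda=\Z^n$ of the following statement, which is suited to induction.

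\begin{theo}\label{thm:lattice}
For each $\Lambda\in\cL$ there is a polynomial $q_{P,\Lambda}$ of degree at most $\ell-1$ such that, for $T\ge\rho$,
\[
T^{-m}N_P(\Lambda,T)=q_{P,\Lambda}(\log T)+O\bigl(\hgt(\Lambda)^{n^3}\rho^\eps(T/\rho)^{-\delta}\bigr).
\]
\end{theo}

\subsection{Unfolding.}
A vector $v$ is \emph{cyclic} for $X$ if
\[
\Delta(X,v):=\det(X^{n-1}v,\dots,Xv,v)\ne0,
\]
and $X$ is \emph{cyclic} if it has such a vector. The cyclic matrices in $V_P$ form one $G$-conjugacy class $V_P^{\rm c}$. If $X\in V_P^{\rm c}$ preserves a lattice $\Lambda$, its $\Lambda$-rational invariant subspaces are the spaces $\ker Q(X)$, where $Q\in\Z[x]$ runs over the at most $2^n$ monic divisors of $P$. Let $\cov_Q(X,\Lambda)$ be the covolume of $\Lambda\cap\ker Q(X)$, a lattice of rank $\deg Q$.

The centralizer of $X\in V_P^{\rm c}$ in $\GL_n(\R)$ is $\R[X]^\times$. Give it the Haar measure $df/|\det f(X)|$, where $df$ is Lebesgue measure on polynomials of degree less than $n$. This group acts simply transitively on cyclic vectors, and its measure corresponds to $dv/|\Delta(X,v)|$. Dividing by the multiplicative Haar measure on $|\det|$ gives a Haar measure on $H_X=\R[X]^\times\cap G$.

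The $X$-stable lattices in $\cL$ form countably many $H_X$-orbits with discrete stabilizers. Let $\nu_X$ be the measure on their union that is locally this Haar measure. Then $g_*\nu_X=\nu_{gXg^{-1}}$. If $\omega$ is the quotient measure on $V_P^{\rm c}\cong G/H_X$, then for $F\ge0$
\begin{equation}\label{eq:unfold}
\int_\cL\sum_{X\in V_P^{\rm c}(\Lambda)}F(X,\Lambda)\,d\mu(\Lambda)=\int_{V_P^{\rm c}}\int F(X,\Lambda)\,d\nu_X(\Lambda)\,d\omega(X).
\end{equation}
Indeed, on each $G$-orbit of pairs $(X,\Lambda)$ both sides are integration against Haar measure.

\section{Integration on $V_P$}

\subsection{Companion coordinates.}
Write $P=x^n+p_1x^{n-1}+\dots+p_n$. Multiplication by $x$ on $\R[x]/(P)$, in the basis $e_i=x^{n-i}$, has matrix $\sC=\sN-\sum p_iE_{i1}$. Let $\sC_T$ be the corresponding matrix for $T^{-n}P(Tx)$, and put $\sC_\infty=\sN$ and $\nu=\nu_\sC$. Then
\begin{equation}\label{eq:companion}
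a_T\sC a_T^{-1}=T\sC_T,\qquad \sC_T=\sN+O(\rho/T)\quad(T\ge\rho).
\end{equation}

The map $g\mapsto(X,v)=(g\sC g^{-1},ge_n)$ is a bijection from $\GL_n(\R)$ to the pairs with $v$ cyclic for $X\in V_P^{\rm c}$. Its inverse is $g=(X^{n-1}v,\dots,v)$. It carries Haar measure $|\det g|^{-n}dg$ to a multiple of $d\omega\,dv/|\Delta|$, with a factor depending only on $n$. Hence $\int F\,d\omega=\int_{|ge_n|\le1}F(g\sC g^{-1})\,d\eta(g)$, where $d\eta$ is a fixed multiple of $|\det g|^{1-n}dg$.

Right multiplication by $\diag(T^{n-1},\dots,T,1)$ scales $\eta$ by $T^m$. So, on putting
\[
\cR_T=\{g:|ge_n|\le1,\ \|g\sC_Tg^{-1}\|\le1\},\quad \bar g=|\det g|^{-1/n}g,\quad X_g=Tg\sC_Tg^{-1},
\]
we obtain $\omega(B_T)=T^m\eta(\cR_T)$ and
\begin{equation}\label{eq:unfold2}
\int_\cL\sum_{X\in V_P^{\rm c}(\Lambda)\cap B_T}F(X,\Lambda)\,d\mu=T^m\int_{\cR_T}\int F(X_g,\bar ga_T\Lambda)\,d\nu(\Lambda)\,d\eta(g).
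\end{equation}
The columns of any $g\in\cR_T$ have length at most $1$. In particular $|\det g|\le1$ and $\|g^{-1}\|\ll|\det g|^{-1}$.

\subsection{Volume of $\cR_T$.}

\begin{lema}\label{lem:volume}
Let $\rho\le T\le\infty$ and $\theta>0$.
\begin{enumerate}
\item $\eta\{g\in\cR_T:|\det g|<\theta\}\ll\theta^c$. In particular $\omega(B_T)\ll T^m$.
\item The parts of $\cR_T$ and $\cR_\infty$ on which $|\det g|\ge\theta$ differ by a set of measure $O(\theta^{-1}\rho/T)$.
\end{enumerate}
\end{lema}

\begin{proof}
For (1), we bound the measure of the open set
\[
\{g:|ge_n|<2,\ \|g\sC g^{-1}\|<2,\ |\det g|<\theta\}
\]
for every real monic $P$ with roots in the unit disc. By Fatou's lemma we may assume that $P$ has distinct roots.

Let $\alpha_j\pm i\beta_j$, with $\beta_j>0$, be the nonreal roots. For $s_j\ge0$ let $D(s)$ be the block diagonal matrix formed from the real roots and the blocks
\[
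\begin{pmatrix}\alpha_j+\sqrt{\beta_js_j}&-(\beta_j+s_j)\\ \beta_j&\alpha_j-\sqrt{\beta_js_j}\end{pmatrix}.
\]
Let $\zeta$ range over the strictly block upper triangular matrices, and $k$ over $\mathrm O(n)$. Shah \cite[\S\S3.4--3.7]{Sh} computes the quotient measure on $V_P$ for the standard Haar measure of the torus. It is $|\disc P|^{-1/2}$ times the image of $dk\,ds\,d\zeta$ under $k(D(s)+\zeta)k^{-1}$, up to a factor depending only on $n$ and the number of real roots. Our Haar measure on the torus is $|\disc P|^{-1/2}$ times the standard one, up to a factor of the same kind. So the discriminant cancels in $\omega$.

It therefore suffices to bound the Lebesgue measure of the $(s,\zeta,v)$ in a bounded set with $|\Delta(D(s)+\zeta,v)|<\theta$. For fixed $s$, this determinant is a polynomial in $(\zeta,v)$ of degree at most $n^2$. Take $v=e_n$, and let $\zeta$ have entries $1$ on the first superdiagonal and $0$ elsewhere. For $X=D(s)+\zeta$ the determinant is then $\prod_iX_{i,i+1}^{\,i}$, of modulus at least $\prod_j\min(1,s_j)^n$. Discard the $s$ with some $s_j<\theta^{1/(2n^2)}$, and apply the Remez inequality to the rest.

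For (2), by \eqref{eq:companion} every $g$ in the difference has $\|g\sN g^{-1}\|=1+O(\theta^{-1}\rho/T)$. The scaling above, applied to $P=x^n$, gives $\eta\{|ge_n|\le1,\ \|g\sN g^{-1}\|\le t\}=t^m\eta(\cR_\infty)$, and (2) follows.
\end{proof}

\section{Upper bounds}

Let $a(d)$ be the number of ideals of index $d$ in $\Z[x]/(P)$. The following is proved in Appendix~\ref{app:ideals}.

\begin{lema}\label{lem:ideals}
Uniformly in $P$ and $t>0$, we have $\sum_{d\le t}a(d)\ll t\log^{n-1}(2+t)$.
\end{lema}

\subsection{Counting cyclic vectors.}

\begin{lema}\label{lem:cyclic}
If $X\in V_P^{\rm c}\cap B_T$, $T\ge1$ and $r>0$, then
\[
\int\#\{v\in\Lambda\text{ cyclic}:|v|\le r\}\,d\nu_X(\Lambda)\ll r^n\log^{n-1}(2T+r).
\]
\end{lema}

\begin{proof}
Let $v$ be cyclic with $|\Delta(X,v)|=d$. The $X$-stable lattices in $\cL$ containing $v$ are the $X$-stable overlattices of $\Z[X]v$ of index $d$. The transpose of $\sC$ is $\GL_n(\Z)$-conjugate to $\sC$, so by duality there are $a(d)$ of them if $d$ is an integer, and there are none otherwise.

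The group $H_X$ acts simply transitively on $\{v:|\Delta(X,v)|=d\}$. Thickening by scalars, we see that the part of this orbit with $|v|\le r$ has measure $\ll\int dv/|\Delta|$, the integral being over $|v|\le2r$, $d\le|\Delta|\le2d$. The left side of the lemma is therefore
\[
\ll\int_{|v|\le2r}|\Delta(X,v)|^{-1}\sum_{d\le|\Delta(X,v)|}a(d)\,dv .
\]
Now use Lemma~\ref{lem:ideals} and $|\Delta(X,v)|\le T^m|v|^n$.
\end{proof}

By \eqref{eq:unfold} and Lemma~\ref{lem:volume}, it follows that for $T\ge1$
\begin{multline}\label{eq:pairs}
\int_\cL\#\{(X,v):X\in V_P(\Lambda)\cap B_T,\ v\in\Lambda\text{ cyclic},\ |v|\le r\}\,d\mu\\
\ll T^mr^n\log^{n-1}(2T+r).
\end{multline}
The left side vanishes if $T<\rho$. The bound is trivially true for $n=1$.

\subsection{Matrices that are not cyclic.}
Let $N_{P,k}(\Lambda,T)$ count the $X\in V_P(\Lambda)\cap B_T$ whose minimal polynomial has degree $k$. For fixed $P$, such matrices are bounded in \cite{LSZ}. We need a bound that is uniform in $P$.

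\begin{prop}\label{prop:noncyclic}
For fixed $B>0$, all $P$ and all $T\ge2$,
\[
\int_{\hgt(\Lambda)\le T^B}N_{P,k}(\Lambda,T)\,d\mu\ll_BT^{m-(n-k)+\eps}.
\]
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Let $r$ be a large multiple of $T^{Bn}$. By (L3), each $X$ being counted has $\gg r^n$ vectors $v\in\Lambda$ with $|v|\le r$ for which $W=\R[X]v$ has dimension $k$. So we may count pairs $(X,v)$ and divide by $r^n$. If $k=n$, we are done by \eqref{eq:pairs}.

Let $k<n$, and fix the minimal polynomial $Q$. Put $\Lambda_1=\Lambda\cap W$, let $h$ be its covolume, and let $\Lambda_2$ be the projection of $\Lambda$ to $W^\perp$. For some $B'=B'(n,B)$ we have $T^{-B'}\ll h\ll T^{B'}$, and $\Lambda_2$, once rescaled, has height $O(T^{B'})$. Moreover $\Lambda=\Lambda_1+(1+u)\Lambda_2$, where $u$ is a point of the torus $\Hom(W^\perp,W)/\mathfrak u$, with $\mathfrak u=\Hom(\Lambda_2,\Lambda_1)$. The lattice $\mathfrak u$ has covolume $h^n$.

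Unfolding the sum over $W$ replaces $d\mu$ by a constant times $h^n\,dh/h$, multiplied by the invariant probability measures in $W$, in the two rescaled lattices, and in $u$.

Write $X=\left(\begin{smallmatrix}X_1&Y\\0&X_2\end{smallmatrix}\right)$. It preserves $\Lambda$ exactly when $X_i\Lambda_i\subset\Lambda_i$ and $Y+X_1u-uX_2\in\mathfrak u$. Since the annihilator of $v$ is the minimal polynomial of $X$, the space $W$ has an invariant complement. This says that $Y$ lies in the image $\mathfrak i$ of the map $u\mapsto X_1u-uX_2$. Fix $X_1$, $X_2$ and $v$. The average over $u$ of the number of admissible $Y$ is at most
\[
\operatorname{vol}(\mathfrak i\cap B_T)/\operatorname{covol}(\mathfrak i\cap\mathfrak u).
\]

Under the trace pairing, the annihilator of $\mathfrak i$ is the space of $b:W\to W^\perp$ with $bX_1=X_2b$. Since $Q(X_2)=0$, evaluation at $v$ maps this space isomorphically onto $W^\perp$. Hence $\dim\mathfrak i=(k-1)(n-k)$. The evaluation map has norm at most $r$, and it sends the intertwiners in $\Hom(\Lambda_1,\Lambda_2)$ into $\Lambda_2$. These intertwiners therefore form a lattice of covolume at least $h^{-1}r^{k-n}$. By duality, $\operatorname{covol}(\mathfrak i\cap\mathfrak u)\ge h^{n-1}r^{k-n}$.

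By \eqref{eq:pairs}, the average number of pairs $(X_1,v)$ is $\ll T^{\binom k2+\eps}r^k/h$. By induction, the average number of $X_2$ is $\ll T^{\binom{n-k}2+\eps}$. The integral is thus
\[
\ll r^{-n}\int h^n\cdot\frac{T^{(k-1)(n-k)}}{h^{n-1}r^{k-n}}\cdot\frac{r^k}{h}\,T^{\binom k2+\binom{n-k}2+\eps}\,\frac{dh}h\ll T^{m-(n-k)+\eps}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}.}
On a fixed small neighbourhood of $\Z^n$ in $\cL$ we have $N_{P,k}(\Lambda,2T)\ge N_{P,k}(\Z^n,T)$. By (L3), every cyclic $X$ has a cyclic vector of bounded length in each such $\Lambda$. Integrate over the neighbourhood, and apply \eqref{eq:pairs} for $k=n$ and Proposition~\ref{prop:noncyclic} for $k<n$. \qed

\medskip
With (L1), the same argument gives, for all $\Lambda\in\cL$ and $T\ge1$,
\begin{equation}\label{eq:crude}
N_{P,k}(\Lambda,T)\ll\hgt(\Lambda)^{nm+1}\,T^{m-(n-k)+\eps}.
\end{equation}

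\subsection{Mass near the cusp.}
For $X\in V_P^{\rm c}$, let $\Omega_X$ be the set of $X$-stable $\Lambda\in\cL$ with $\cov_Q(X,\Lambda)\ge1$ for all $Q$.

\begin{prop}\label{prop:cusp}
If $X\in V_P^{\rm c}\cap B_T$, $T\ge2$ and $Y\ge1$, then
\[
\nu_X\{\Lambda\in\Omega_X:\hgt(\Lambda)\ge Y\}\ll T^\eps Y^{-1}.
\]
\end{prop}

For irreducible $P$ this follows from Lemma~\ref{lem:cyclic}, since all nonzero lattice vectors are cyclic. In general we unfold to a Tate integral, as is done for torus packets in \cite{ELMV}.

\begin{proof}
Let $\hat\nu$ be the measure on $X$-stable lattices of all covolumes that is locally the Haar measure of $\R[X]^\times$. Let $\hat\Omega$ be the set on which $\cov_Q\ge e^{-n}$ for all $Q$ and $\cov_P\le e^n$.

Take $\Lambda\in\hat\Omega$ with successive minima $l_1\le\dots\le l_n$. Let $k$ be the least index with $l_{k+1}>Tl_k$, or $k=n$ if there is none. The lattice vectors of length at most $l_k$ span an invariant subspace, so $l_1\cdots l_k\gg1$, and hence $l_1\gg T^{-n}$. By (L3) and Lemma~\ref{lem:cyclic}, with $r$ a power of $T$,
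\begin{equation}\label{eq:totalmass}
\hat\nu(\hat\Omega)\ll T^\eps .
\end{equation}
Also $\Lambda$ has a cyclic vector $v$ of length $O(T^A)$, and the vectors $X^j(P/Q)(X)v$ span $\ker Q(X)$. So $|\log\cov_Q|\ll\log T$ on $\hat\Omega$.

\emph{Decomposition into genera.} Put $\mathcal A=\Q[x]/(P)$ and identify $\R^n$ with $\mathcal A\otimes\R$. Each $X$-stable lattice is $f\Lambda'$ with $f\in\R[X]^\times$ and $\Lambda'\subset\mathcal A$. An idele $a=(a_\infty,a_{\rm f})$ of $\mathcal A$ sends it to $a_\infty f(\mathcal A\cap a_{\rm f}^{-1}\hat\Lambda')$, where $\hat\Lambda'=\Lambda'\otimes\hat\Z$. This is an action of the idele class group $\cJ$ of $\mathcal A$, with compact stabilizers. It commutes with $\R[X]^\times$, and so preserves $\hat\nu$.

Let $P_1,\dots,P_s$ be the distinct irreducible factors of $P$, and let $|a|_i$ be the idele norm in the field $\Q[x]/(P_i)$. The map $a\mapsto(\log|a|_i)$ from $\cJ$ onto $\R^s$ is proper. Normalize the Haar measure $da$ so that its image is Lebesgue measure. For $Q=\prod P_i^{j_i}$, the idele $a$ multiplies $\cov_Q$ by $\prod|a|_i^{j_i}$.

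Consider an orbit $\cJ\Lambda_0$ with $\Lambda_0\in\Omega_X$. On it, $\hat\nu$ is a constant $\kappa$ times the image of $da$. We have $a\Lambda_0\in\hat\Omega$ whenever all $|\log|a|_i|\le1$. So by \eqref{eq:totalmass}, the constants $\kappa$ of these orbits have sum $O(T^\eps)$. Conversely, $a\Lambda_0\in\hat\Omega$ forces $\log|a|_i=O(\log T)$.

Thicken $\Omega_X$ by scalars in $[1,e^{1/n}]$, and put $r=2/Y$. A nonzero lattice vector generates $\ker Q(X)$ for some $Q\ne1$. Fix such a $Q$, of degree $k$, and put $\cB=\Q[x]/(Q)$. Identify $\ker Q(X)$ with $\cB\otimes\R$ so that $E=\Lambda_0\cap\ker Q(X)$ lies in $\cB$. The lattice $a\Lambda_0\cap\ker Q(X)$ is $bE$, where $b$ is the image of $a$ in the idele class group $\cJ_Q$ of $\cB$. On the thickened set its covolume is at least $1$. The norms $|a|_i$ with $P_i\nmid Q$ contribute only a power of $\log T$. It is therefore enough to show that
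\begin{equation}\label{eq:tate}
I:=\int_{\cJ_Q}\#\{v\in bE\text{ invertible}:|v|\le r\}\operatorname{covol}(bE)^{1+\eps}\,db\ll T^{A\eps}r^k,
\end{equation}
where $db$ is normalized in the same way as $da$.

\emph{The Tate integral.} Let $\varrho$ be the product of the residues at $1$ of the Dedekind zeta functions of the residue fields of $\cB$. Let $z_p$ be the product of their Euler factors at $p$, evaluated at $1$. Give $E_p=E\otimes\Z_p$ volume one, and put $dy_\infty=dv/\operatorname{covol}(E)$. Then the measure
\[
\frac{dy_\infty}{|Ny_\infty|}\prod_p\frac{z_p\,dy_p}{|Ny_p|_p}
\]
induces $\varrho\,db$ on $\cJ_Q$. This is Tate's volume formula for each residue field, together with the fact that the unipotent radical has Tamagawa number one \cite{We}.

Let $\Delta_E(y)$ be the determinant of $y,xy,\dots,x^{k-1}y$ in a basis of $E$. It is a rational multiple of the norm $Ny$, and it is integral on $E$. Unfolding and the product formula give
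\[
\varrho I=\int_{|v|\le r}|v\wedge Xv\wedge\dots\wedge X^{k-1}v|^\eps\,dv\ \prod_pz_p\int_{E_p}|\Delta_E(y)|_p^\eps\,dy .
\]
The first factor is $O(T^{A\eps}r^k)$. Each local factor is at most $(1-1/p)^{-n}$. So the primes dividing $\disc(P_1\cdots P_s)$, an integer of size $O(T^A)$, contribute $O(T^\eps)$.

For any other prime, $z_p=1+n_p/p+O(p^{-2})$, where $n_p$ is the number of distinct roots $\alpha$ of $Q$ modulo $p$. If $\Delta_E(y)$ is a unit, then $y$ generates each of the nonzero spaces $E/(p,x-\alpha)E$. By the Chinese remainder theorem, this happens with probability at most $(1-1/p)^{n_p}$. The local factor is thus at most $1+O(p^{-1-\eps})$.

Finally, $\varrho\gg T^{-\eps}$ by the Brauer--Siegel theorem for fields of bounded degree \cite[Ch.~XVI]{La}. This proves \eqref{eq:tate}.
\end{proof}

\section{Equidistribution of the translates}

This section is independent of Sections 3 and 4. Put $L=n-1$ and $D=n^2-1$. Write $\g=\mathfrak{sl}_n(\R)=\bigoplus_{|\lambda|\le L}\g_\lambda$, where $\Ad(a_S)$ acts on $\g_\lambda$ by $S^\lambda$. Thus $\g_L=\R E_{1n}$ and $\g_{-L}=\R E_{n1}$. Put
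\[
V^\lambda(t)=\Ad(z(t))^{-1}\g_{<\lambda}.
\]
The space $\g_{\ge\lambda}$ is invariant under $\Ad(z(t))$. So it is a complement to $V^\lambda(t)$, and the angle between them is bounded below for $t\in[0,1]^L$.

\subsection{Position of the subspaces.}

\begin{lema}\label{lem:position}
\begin{enumerate}
\item For $1\le\lambda\le L$ there are $t,t'\in\R^L$ with $V^\lambda(t)\oplus V^{1-\lambda}(t')=\g$.
\item The lines $V^{1-L}(t)$ span a subspace of dimension $M=n^2-n+1$ that contains $\g_{\ge0}$.
\end{enumerate}
\end{lema}

\begin{proof}
In the principal $\SL_2$ containing $\exp\sN$ and the $a_S$, write $\exp\sN=uwb$. Here $u$ and $b$ are lower triangular, and $w$ is the Weyl element. Then $\Ad(\exp\sN)\g_{\le-\lambda}=\Ad(u)\g_{\ge\lambda}$, which is a complement to $\Ad(u)\g_{<\lambda}=\g_{<\lambda}$. This gives (1).

The span in (2) is the smallest subspace containing $E_{n1}$ that is invariant under every $\operatorname{ad}\sN^j$. Identify $\M_n(\R)$ with $\R[x,y]/(x^n,y^n)$ by $x^iy^j\mapsto\sN^iE_{n1}\sN^j$. Then $\operatorname{ad}\sN^j$ is multiplication by $x^j-y^j$. The $d$ forms $(x-y)^{d-j}(x^j-y^j)$, $1\le j\le d$, vanish to different orders along $x=y$. Hence they span the forms of degree $d$ divisible by $x-y$. The span is therefore $\R E_{n1}\oplus[\sN,\M_n(\R)]$. The second summand is the annihilator of $\R[\sN]$ under the trace form. It has dimension $n^2-n$ and contains $\g_{\ge0}$.
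\end{proof}

\subsection{Avoiding sets of small measure.}

\begin{prop}\label{prop:avoid}
There is an integer $A_1\le n^{O(1)}$ with the following property. Let $J\ge A_1$ be an integer, put $k=J^2$, and let $S$ be large in terms of $n$ and $J$. Let $t_1,\dots,t_k$ be independent and uniform on $[0,1]^L$. Fix $Y_0\in\cL$ and put $Y_i=a_Sz(t_i)Y_{i-1}$. If the $S^{-J}$-neighbourhood of a Borel set $E\subset\cL$ has measure at most $S^{-A_1}$, then
\[
\operatorname{Prob}\bigl(Y_k\in E,\ \hgt(Y_i)\le S\text{ for }1\le i\le k\bigr)\le1/S .
\]
\end{prop}

We suppose that this event has larger probability, and we condition on it until the end of the proof. Terms $O(1)$ may depend on $J$, but the exponents $A$ do not. Let $\iota_i\ge0$ be the expected relative entropy, with respect to Lebesgue measure, of the law of $t_i$ given $t_1,\dots,t_{i-1}$. By the chain rule,
\begin{equation}\label{eq:iota}
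\iota_1+\dots+\iota_k\le\log S .
\end{equation}

Write $\cH$ for Shannon entropy. We say that a random variable $U$ \emph{pins} $U'$ if each value of $U$ leaves only $O(1)$ possible values for $U'$. In that case $\cH(U'\mid U)=O(1)$.

For $j\ge0$ put $r_j=S^{-n-1-j}$, and choose a maximal $r_j$-separated subset of $\{\hgt\le S\}$. By (L1), $r_j$ is far below the injectivity radius there, so this subset has $O(r_j^{-D})$ points. Let $Y[j]$ be its nearest point to $Y$, and write $Y=\exp(r_j\xi_j)Y[j]$, with $\xi_j\in\g$ bounded. For a subspace $V\subset\g$, let $\langle\xi\rangle_V$ be the cube, in a fixed grid of mesh $1/S$, that contains the orthogonal projection of $\xi$ to $V^\perp$. Thus $\langle\xi\rangle_V$ records $\xi$ modulo $V$ to precision $1/S$.

The variables $Y[j+1]$ and $(Y[j],\langle\xi_j\rangle_0)$ pin each other. Define the entropy defect
\[
F_i(j)=D\log(1/r_j)-\cH(Y_i[j]).
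\]
Then $-O(1)\le F_i(j)\le D\log(1/r_j)$, and $F_i(j')\ge F_i(j)-O(1)$ for $j'\ge j$.

Fix $1\le i<k$, and abbreviate $Y=Y_i$ and $t=t_{i+1}$. For $1-L\le\lambda\le L$ put
\[
p_\lambda(j)=\dim\g_{\ge\lambda}\cdot\log S-\cH\bigl(\langle\xi_j\rangle_{V^\lambda(t)}\mid t,Y[j]\bigr)\ \ge-O(1).
\]

\begin{lema}\label{lem:step}
For $j\ge L$,
\[
F_{i+1}(j)\le F_i(j-L)+\sum_{\lambda=1-L}^Lp_\lambda(j+\lambda-1)+\iota_{i+1}+O(1).
\]
\end{lema}

\begin{proof}
Put $U=Y_{i+1}[j]$. Take two outcomes $Y,Y'$ with the same $t$ and $U$. Then $Y'=\exp(w)Y$ with $\Ad(a_Sz(t))w=O(r_j)$. Hence $w=O(r_{j-L})$, and $w$ lies within $O(r_{j+\lambda})$ of $V^\lambda(t)$ for each $\lambda$.

The first fact shows that $(t,U)$ pins $Y[j-L]$. The mutual information of $t$ and $Y$ is at most $\iota_{i+1}$. Therefore
\[
\cH(U)\ge\cH(Y[j-L])-\iota_{i+1}+\cH(U\mid t,Y[j-L])-O(1).
\]

Now let $l=j+\lambda-1$. If also $Y[l]=Y'[l]$, then $w=r_l(\xi_l'-\xi_l)+O(r_l^2)$. By the second fact, $(t,U,Y[l])$ pins $\Theta=\langle\xi_l\rangle_{V^\lambda(t)}$. On the other hand, $(t,Y[l+1])$ pins $(Y[l],\Theta)$. So
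\[
\cH(U\mid t,Y[l])\ge\cH(\Theta\mid t,Y[l])+\cH(U\mid t,Y[l+1])-O(1).
\]
Add these inequalities over $\lambda$, and use $\dim\g_{\ge\lambda}+\dim\g_{\ge1-\lambda}=D$.
\end{proof}

The gain comes from the constant $c_0$ in the next lemma.

\begin{lema}\label{lem:gain}
Put $c_0=1/(2M+1)$. For $j\ge0$,
\[
\sum_{\lambda=1-L}^Lp_\lambda(j)\le(L-c_0)\bigl(F_i(j+1)-F_i(j)\bigr)+A(\iota_i+\iota_{i+1})+O(1).
\]
\end{lema}

\begin{proof}
Write $\xi=\xi_j$ and $p_\lambda=p_\lambda(j)$. Let $\lesssim$ denote inequality up to an error $A(\iota_i+\iota_{i+1})+O(1)$.

Take copies $\bt=(t^1,\dots,t^M)$ of $t$ that are conditionally independent given $Y$. The mutual information of $\bt$ and $Y$ is at most $M\iota_{i+1}$. So is the relative entropy of $\bt$ with respect to Lebesgue measure. For a subspace $V$ depending on $\bt$, of almost surely constant dimension, put
\[
e(V)=\dim V\cdot\log S-\cH\bigl(\langle\xi\rangle_0\mid\langle\xi\rangle_V,Y[j],\bt\bigr),\qquad e=e(\g).
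\]
The chain rule, and the fact that conditioning lowers entropy, give $e(V)\le e(V')+O(1)$ for $V\subset V'$, and
\begin{equation}\label{eq:basic}
e\lesssim F_i(j+1)-F_i(j),\qquad p_\lambda\le e-e(V^\lambda(t^a))+O(1)\quad(1\le a\le M).
\end{equation}

\emph{Subadditivity.} Suppose that $V\cap V'=0$ almost surely, and let $\angle$ be the product of the sines of the principal angles between $V$ and $V'$. In the next display all entropies are also conditioned on $(Y[j],\bt)$. Up to $O(1)$,
\begin{align*}
\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_{V+V'})
&=\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_V)+\cH(\langle\xi\rangle_V\mid\langle\xi\rangle_{V+V'})\\
&\ge\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_V)+\cH(\langle\xi\rangle_V\mid\langle\xi\rangle_{V'})\\
&\ge\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_V)+\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_{V'})-\mathbb E\log(1/\angle).
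\end{align*}
The last step holds because $\langle\xi\rangle_V$ and $\langle\xi\rangle_{V'}$ together leave $O(1/\angle)$ values for $\langle\xi\rangle_0$.

In each application below, $\angle\gg|f(\bt)|$ for a nonzero polynomial $f$ of degree at most $A$ that depends only on $n$. This follows from Lemma~\ref{lem:position} on taking exterior products of bases. By the Remez inequality, $|f|^{-c}$ is integrable on the cube. The variational inequality for relative entropy then gives
\[
c\,\mathbb E\log(1/|f|)\le M\iota_{i+1}+\log\textstyle\int|f|^{-c}.
\]
So in these applications
\begin{equation}\label{eq:subadd}
e(V\oplus V')\lesssim e(V)+e(V').
\end{equation}
Apply this to $\g=V^\lambda(t^1)\oplus V^{1-\lambda}(t^2)$ and to $\g=V^\lambda(t^1)\oplus\g_{\ge\lambda}$. With \eqref{eq:basic} we obtain
\begin{equation}\label{eq:two}
p_\lambda+p_{1-\lambda}\lesssim e,\qquad p_\lambda\lesssim e(\g_{\ge\lambda}).
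\end{equation}

\emph{The highest root direction has no defect.} We have $Y=\exp(sE_{1n})Y^*$, where $s$ is $S^L$ times the last coordinate of $t_i$. The point $Y^*$ is a function of the variable $\mathcal F$ formed by $t_1,\dots,t_{i-1}$ and the other coordinates of $t_i$. Put $s[j]=\lfloor s/r_j\rfloor$. Then
\[
\cH(s[j+1]\mid\mathcal F)\ge\log(S^L/r_{j+1})-\iota_i,\qquad
\cH(s[j]\mid\mathcal F)\le\log(S^L/r_j)+O(1).
\]
The pair $(\mathcal F,s[j])$ pins $(Y[j],\langle\xi\rangle_{\g_L})$. Together with $(Y[j],\langle\xi\rangle_0)$, it pins $s[j+1]$. Hence
\[
\cH(\langle\xi\rangle_0\mid\langle\xi\rangle_{\g_L},Y[j])\ge\cH(s[j+1]\mid s[j],\mathcal F)-O(1)\ge\log S-\iota_i-O(1).
\]
Conditioning on $\bt$ costs at most $M\iota_{i+1}$. So $e(\g_L)\lesssim0$, and $p_L\lesssim0$ by \eqref{eq:two}.

\emph{Conclusion.} Put $y=e-p_{1-L}$. Bound each pair $p_\lambda+p_{1-\lambda}$ with $1\le\lambda<L$ by \eqref{eq:two}. This gives
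\begin{equation}\label{eq:first}
\textstyle\sum_\lambda p_\lambda\lesssim(L-1)e+p_L+p_{1-L}\lesssim Le-y .
\end{equation}
By \eqref{eq:basic}, each of the $M$ lines $V^{1-L}(t^a)$ has defect at most $y+O(1)$. By Lemma~\ref{lem:position}, their sum is almost surely direct and contains $\g_{\ge0}$. So $e(\g_{\ge0})\lesssim My$ by \eqref{eq:subadd}, and hence $p_0,p_1\lesssim My$. Bounding the pairs with $2\le\lambda\le L$ by \eqref{eq:two}, we get
\begin{equation}\label{eq:second}
\textstyle\sum_\lambda p_\lambda\lesssim(L-1)e+2My .
\end{equation}
Add $2M$ times \eqref{eq:first} to \eqref{eq:second}. This yields $\sum p_\lambda\lesssim(L-c_0)e$, and \eqref{eq:basic} finishes the proof.
\end{proof}

\subsubsection*{Proof of Proposition~\ref{prop:avoid}.}
Put $w=1-1/J$ and $\Psi_i=\sum_{j\ge0}w^jF_i(j)$. Summation by parts gives
\[
\sum_jw^j\bigl(F_i(j+1)-F_i(j)\bigr)\le\frac{\Psi_i}{Jw}+O(1).
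\]
Multiply the inequality of Lemma~\ref{lem:step} by $w^j$ and sum over $j\ge L$. For $j<L$ use the trivial bound on $F_{i+1}(j)$. The term $p_\lambda(l)$ receives weight at most $w^{l+1-L}$. So by Lemma~\ref{lem:gain},
\[
\Psi_{i+1}\le\Bigl(w^L+\frac{L-c_0}{Jw^L}\Bigr)\Psi_i+A\log S+AJ(\iota_i+\iota_{i+1})+O(1).
\]
The bracket is at most $1-c_0/J+3L^2/J^2$, and hence at most $1-c_0/(2J)$, if $A_1$ is large enough. Trivially $\Psi_1\le AJ^2\log S$. Iterating $k-1$ times and using \eqref{eq:iota}, we get $\Psi_k\le AJ\log S+O(1)$.

On the other hand, $\Psi_k\ge\sum_{j\ge J}w^jF_k(J)-O(1)\ge JF_k(J)/4-O(1)$. Hence $F_k(J)\le A\log S+O(1)$, with $A$ independent of $J$. So $Y_k[J]$ takes $\gg r_J^{-D}S^{-A}$ values. The balls of radius $r_J/2$ about these values are disjoint and lie in the $S^{-J}$-neighbourhood of $E$. This neighbourhood therefore has measure $\gg S^{-A}$, which is a contradiction if $A_1\ge A+1$. \qed

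\subsection{Proof of Theorem~\ref{thm:equi}.}
We may assume that $\|\varphi\|\le1$, that $\int\varphi\,d\mu=0$, and that $R$ is large. Take $J=4A_1+14$, $k=J^2$, $S=R^{1/k}$ and $Y_0=\Lambda$. We have $Y_i=a_{S^i}z(t_1+t')\Lambda$, where $t'=O(1/S)$ is independent of $t_1$. So the law of $Y_i$ is within $O(1/S)$, in total variation, of that of $a_{S^i}z(t_1)\Lambda$.

\emph{Heights.} Let $0\ne w\in\bigwedge^d\R^n$, and let $\sN$ act as a derivation. The last nonzero vector $\sN^jw$ is a sum of highest weight vectors for the principal $\SL_2$, so its weights are nonnegative. Hence the projection of $z(t)w$ to the nonnegative weights does not vanish identically. By compactness, $\sup_t|a_{R'}z(t)w|\gg|w|$ for all $R'\ge1$, the supremum being over the cube.

We use the nondivergence theorem of Kleinbock and Margulis \cite[Theorem~5.2]{KM} in the following form. Let $g(t)$ be a polynomial map of degree at most $n$ from the cube to $\SL_n(\R)$, and let $\sigma\le1/n$. If every nonzero sublattice of $g(t)\Lambda$ attains covolume at least $\sigma$ for some $t$, then $\hgt(g(t)\Lambda)>S$ only on a set of measure $O((S\sigma)^{-c})$. By (L1) we may take $\sigma\gg\hgt(\Lambda)^{-n}$, and we may assume $c\le1/n$. Thus
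\begin{equation}\label{eq:heights}
\operatorname{Prob}(\hgt(Y_i)>S)\ll\hgt(\Lambda)S^{-c}.
\end{equation}

\emph{Spectral gap.} Put $u(s)=\exp(sE_{1n})$. The representation of the corresponding root $\SL_2(\R)$ on $L^2_0(\cL)$ is tempered. For $n\ge3$ see \cite[Ch.~V]{HT}. For $n=2$ it holds because the modular surface has no exceptional eigenvalue. Expanding $\varphi$ under $\mathrm{SO}(2)$ and applying \cite{CHH}, we get $|\langle\varphi\circ u(s),\varphi\rangle|\ll(1+|s|)^{-1/2}$.

Put $s_0=S^{2A_1+6}$ and $\tilde\varphi=s_0^{-1}\int_0^{s_0}\varphi\circ u(s)\,ds$. Then $\int|\tilde\varphi|^2d\mu\ll s_0^{-1/2}$, and $\tilde\varphi$ has Lipschitz constant $O(s_0^2)$. The $S^{-J}$-neighbourhood of $E=\{|\tilde\varphi|\ge2/S\}$ lies in $\{|\tilde\varphi|\ge1/S\}$, which has measure $O(S^{-A_1-1})$. By Proposition~\ref{prop:avoid} and \eqref{eq:heights},
\[
\int\tilde\varphi(a_Rz(t)\Lambda)\,dt\ll\hgt(\Lambda)S^{-c}.
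\]
Finally, multiplying $a_Rz(t)$ on the left by $u(s)$ only shifts the last coordinate of $t$ by $sR^{-L}$. So replacing $\tilde\varphi$ by $\varphi$ changes the integral by $O(s_0/R)=O(1/S)$. \qed

\section{Construction of $q_P$}

Let $\cD$ be the set of monic divisors $Q\ne1,P$ of $P$ in $\Z[x]$. For $Q\in\cD$ of degree $k$, put $\beta_Q=k(n-k)/2$. Let $\psi(y)=\min(1,\max(0,y))$. For $b\in\R^\cD$ define the truncated count
\[
N^*(\Lambda,T,b)=\sum_{X\in V_P^{\rm c}(\Lambda)\cap B_T}\ \prod_{Q\in\cD}\psi\bigl(\log\cov_Q(X,\Lambda)-b_Q\bigr).
\]
If $P$ is irreducible, this is $N_P(\Lambda,T)$. In the next two propositions we assume that
\begin{equation}\label{eq:range}
1\le\tau\le T/\rho,\qquad 0\le b_Q=\log\tau+O(1)\quad(Q\in\cD).
\end{equation}

\subsection{The truncated count.}

\begin{prop}\label{prop:generic}
There is a function $\Phi$ on $\R^\cD$, depending only on $P$, such that if \eqref{eq:range} holds and $\hgt(\Lambda_0)\le\tau^c$, then
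\[
T^{-m}N^*(\Lambda_0,T,b)=\Phi(\beta\log T-b)+O(T^\eps\tau^{-c}).
\]
\end{prop}

\begin{proof}
Let $Q\in\cD$ have degree $k$. Let $w_Q$ be the exterior product of the basis $x^jP/Q$, $k>j\ge0$, of $\ker Q(\sC)$. The coefficient of $e_1\wedge\dots\wedge e_k$ in $w_Q$ is $1$, and
\begin{equation}\label{eq:wQ}
a_Tw_Q=T^{\beta_Q}\bigl(e_1\wedge\dots\wedge e_k+O(\rho/T)\bigr).
\end{equation}
For $\sC$-stable $\Lambda$ put $h_Q(\Lambda)=\log(\cov_Q(\sC,\Lambda)/|w_Q|)$. Let $\Omega(T)$ be the set of such $\Lambda\in\cL$ with $h_Q\ge-\beta_Q\log T$ for all $Q\in\cD$. Then $a_T\Omega(T)\subset\Omega_{T\sC_T}$. So by Proposition~\ref{prop:cusp}, for $T\ge\rho$ and $Y\ge1$,
\begin{equation}\label{eq:tight}
\nu\{\Lambda\in\Omega(T):\hgt(a_T\Lambda)\ge Y\}\ll T^\eps/Y .
\end{equation}

Put $\gamma_Q(g)=\log|\bar ge_1\wedge\dots\wedge\bar ge_k|$. On $\cR_T$ and on $\cR_\infty$ this is at most $\log(1/|\det g|)$. Define
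\[
W_{g,y}(\Lambda)=\prod_Q\psi\bigl(h_Q(\Lambda)+\gamma_Q(g)+y_Q\bigr),\qquad
\Phi(y)=\int_{\cR_\infty}\int W_{g,y}\,d\nu\,d\eta(g).
\]
For $y=\beta\log T-b+O(1)$, the function $W_{g,y}$ is supported in $\Omega(T')$ with $T'\asymp T|\det g|^{-2}$. By \eqref{eq:tight} and Lemma~\ref{lem:volume}, $\Phi$ and its Lipschitz constant are $O(T^\eps)$ in this range of $y$. For the same reason, the $g$ with $|\det g|<\theta$ contribute $O(T^\eps\theta^c)$ to $\Phi$. In view of \eqref{eq:crude}, we may now assume that $\tau$ is large.

Put $y=\beta\log T-b$ and $R=\tau^{1/(2n^2)}$. Let $Y$, $1/\theta$ and $1/\kappa$ be small powers of $\tau$, to be chosen below, with $\theta\ge1/R$. Let $\varphi\ge0$ be supported in the $\kappa$-ball about $\Lambda_0$, with $\int\varphi\,d\mu=1$ and $\|\varphi\|\ll\kappa^{-n^2}$. By (L1), such a function exists if $\hgt(\Lambda_0)\le\tau^c$. We evaluate $T^{-m}\int\varphi N^*\,d\mu$ by \eqref{eq:unfold2}.

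For each $g$, the weight in $N^*$ is supported in $\Omega_{X_g}$. So by Proposition~\ref{prop:cusp} and Lemma~\ref{lem:volume}, the $g$ with $|\det g|<\theta$ contribute $O(T^\eps\|\varphi\|\theta^c)$.

Suppose that $|\det g|\ge\theta$. Then $|ge_1\wedge\dots\wedge ge_k|\ge\theta$, and \eqref{eq:wQ} gives
\[
\log\cov_Q(X_g,\bar ga_T\Lambda)-b_Q=h_Q(\Lambda)+\gamma_Q(g)+y_Q+O(\theta^{-1}\rho/T).
\]
The weight thus differs from $W_{g,y}$ by $O(\theta^{-1}\rho/T)$. Since $\tau\theta$ is much larger than $R^{\beta_Q}$, both weights are supported in $\Omega(T/R)$, even after bounded shifts of the $h_Q$.

For $t\in[0,1]^{n-1}$, let $h(t)\in H_\sC$ be the exponential of the trace-free part of $\sum_jt_j(R\sC/T)^j$. It preserves $\nu$. The eigenvalues of its logarithm are $O(R\rho/T)$, so it changes each $h_Q$ by $O(R\rho/T)$. By \eqref{eq:companion},
\[
a_Th(t)=\bigl(I+O(R^n\rho/T)\bigr)\,a_Rz(t)\,a_{T/R}.
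\]
Replace $\Lambda$ by $h(t)\Lambda$ in the inner integral of \eqref{eq:unfold2}, and average over $t$. Discard the $\Lambda$ with $\hgt(a_{T/R}\Lambda)\ge Y$, using \eqref{eq:tight} at $T/R$. To the others apply Theorem~\ref{thm:equi} with the function $\varphi\circ\bar g$, whose norm is $O(\|\varphi\|/\theta)$. The inner integral becomes
\[
\int W_{g,y}\,d\nu+O\Bigl(T^\eps\|\varphi\|\theta^{-1}\bigl(R^n\rho/T+Y^{-1}+YR^{-c}\bigr)\Bigr).
\]

Here $R^n\rho/T\le\tau^{-1/2}$. Choose $Y=R^{c/2}$, with $c$ from Theorem~\ref{thm:equi}, and $\theta=Y^{-1/2}$. Replace $\cR_T$ by $\cR_\infty$, using Lemma~\ref{lem:volume}(2). We obtain
\[
T^{-m}\int\varphi(\Lambda)N^*(\Lambda,T,b)\,d\mu=\Phi(y)+O(T^\eps\kappa^{-n^2}\theta^c).
\]

Moving a lattice by $\kappa$ changes the norms of its endomorphisms and the covolumes of its sublattices by factors $e^{O(\kappa)}$. So $N^*(\Lambda_0,T,b)$ lies between two such averages, with $\log T$ and $b$ shifted by $O(\kappa)$. These shifts cost $O(T^\eps\kappa)$. It remains to choose $\kappa$ with $\kappa^{n^2+1}=\theta^c$.
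\end{proof}

\subsection{Invariant subspaces of small covolume.}
We argue by induction on $\ell$. Assume Theorem~\ref{thm:lattice} for polynomials of any degree with fewer than $\ell$ factors, and put $\delta'=n^{-A_0(\ell-1)}$.

\begin{prop}\label{prop:flags}
If \eqref{eq:range} holds and $\hgt(\Lambda)\le\tau$, then
\[
T^{-m}\bigl(N_P(\Lambda,T)-N^*(\Lambda,T,b)\bigr)=p_b(\log T)+O\bigl(\tau^AT^\eps(T/\rho)^{-\delta'}\bigr).
\]
Here $p_b$ is a polynomial of degree at most $\ell-2$, equal to zero if $\ell=1$. It depends on $P$, on $\Lambda$ and continuously on $b$, but not on $T$.
\end{prop}

\begin{proof}
Let $\ell\ge2$, and put $\chi_Q=1-\psi(\log\cov_Q-b_Q)$. By \eqref{eq:crude}, the matrices that are not cyclic number $O(\tau^AT^{m-1+\eps})$, which is negligible. Apart from them, the difference is
\[
\sum_{\emptyset\ne\mathcal S\subset\cD}(-1)^{|\mathcal S|+1}\sum_{X\in V_P^{\rm c}(\Lambda)\cap B_T}\ \prod_{Q\in\mathcal S}\chi_Q .
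\]
The factor $\chi_Q$ vanishes unless $\cov_Q\ll\tau$. By (L2), only $O(\tau^A)$ subspaces occur as $\ker Q(X)$.

Consider a flag $0=W_0\subset\dots\subset W_s=\R^n$ of such subspaces, with $s\ge2$. Let $\Lambda_i$ be the projection of $\Lambda\cap W_i$ orthogonal to $W_{i-1}$. Let $n_i$ be its rank and $m_i=\binom{n_i}2$. Once rescaled, $\Lambda_i$ has height $O(\tau^A)$.

An endomorphism of $\Lambda$ that preserves the flag has diagonal blocks $X_i$ preserving $\Lambda_i$, and all such blocks occur. Given the $X_i$, the part $Y$ above the diagonal ranges over a translate of a fixed lattice $\mathfrak u$ of rank $d=m-\sum m_i\ge1$. The successive minima of $\mathfrak u$ lie between $\tau^{-A}$ and $\tau^A$, up to constants. Also $\|X\|^2=\|Y\|^2+\sum\|X_i\|^2$.

\emph{Sets $\mathcal S$ that are not chains under divisibility.} In this case $X$ preserves two of our subspaces $W,W'$, neither containing the other. Use the flag $0\subset W\subset\R^n$. Not every map $\R^n/W\to W$ carries the image of $W'$ into $W'$. So, given $X_1$ and $X_2$, the block $Y$ is confined to a proper affine subspace, and it has $O(\tau^AT^{d-1})$ values. By \eqref{eq:crude}, the total is $O(\tau^AT^{m-1+\eps})$.

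\emph{Chains.} Let $\mathcal S$ be $Q_1\mid\dots\mid Q_{s-1}$, and put $Q_0=1$, $Q_s=P$ and $P_i=Q_i/Q_{i-1}$. Fix the flag; this fixes the weight $\prod\chi_Q$. For cyclic $X$, the conditions $W_i=\ker Q_i(X)$ say that $X$ preserves the flag and that $X_i$ has characteristic polynomial $P_i$. We may drop the cyclicity condition by \eqref{eq:crude}. Put $N_i(t)=N_{P_i}(\Lambda_i,t)$, and let $v_d$ be the volume of the unit ball in $\R^d$. Counting the lattice points $Y$ in a ball, we get
\begin{equation}\label{eq:conv}
\frac{v_d}{\operatorname{covol}(\mathfrak u)}\int\Bigl(T^2-\sum t_i^2\Bigr)_+^{d/2}\prod_idN_i(t_i)+O(\tau^AT^{m-1+\eps}).
\end{equation}

If $n_i=1$, then $dN_i$ is a unit mass at a point of $[0,\rho]$. Moving it to $0$ changes the integrand by $O(\rho T^{d-1})$.

If $n_i\ge2$, put $M_i(t)=t^{m_i}q_{P_i,\Lambda_i}(\log t)$. By the induction hypothesis and \eqref{eq:crude}, $q_{P_i,\Lambda_i}(\log t)\ll\tau^A\rho^\eps$ for $\rho\le t\le e\rho$. So this polynomial and its derivative are $O(\tau^A\rho^\eps(1+|\log(t/\rho)|)^n)$ for all $t>0$. It follows that $N_i$ and $M_i$ have total variation $O(\tau^AT^{m_i+\eps})$ on $[0,T]$. Treating $t\le\rho$ and $t\ge\rho$ separately, we also get
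\[
\sup_{0\le t\le T}|N_i(t)-M_i(t)|\ll\tau^AT^{m_i+\eps}(T/\rho)^{-\delta'}.
\]

The integrand in \eqref{eq:conv} is monotone in each variable and at most $T^d$. Integration by parts therefore lets us replace each $dN_i$ in turn by $dM_i$, with an acceptable error. After the substitution $t_i=Tu_i$, the resulting integral is $T^m$ times a polynomial in $\log T$ of degree at most $\ell-s\le\ell-2$. Summing over flags and chains gives $p_b$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lattice}.}
Put $f(t)=e^{-mt}N_P(\Lambda,e^t)$. For $u\ge0$ let $I_u=[\log\rho+u,\log\rho+u+2]$. Take $\tau=e^{c\delta'u}$, with $c$ so small that $\tau^Ae^{-\delta'u}\le\tau^{-1}$ in Proposition~\ref{prop:flags}.

For $t\in I_u$ and $0\le\sigma\le1$, apply Propositions~\ref{prop:generic} and~\ref{prop:flags} with
\[
T=e^{t+\sigma},\qquad b_Q=\log\tau+\sigma\beta_Q .
\]
The argument $\beta\log T-b$ of $\Phi$ does not depend on $\sigma$. So $\Phi$ cancels when we subtract the case $\sigma=0$. Hence there is $\delta_1=c\delta'$ such that, for $u\ge u_0:=\delta_1^{-1}\log\hgt(\Lambda)$,
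\begin{equation}\label{eq:difference}
f(t+\sigma)-f(t)=\pi_\sigma(t)+O(\rho^\eps e^{-\delta_1u})\qquad(t\in I_u).
\end{equation}
Here $\pi_\sigma$ is a polynomial of degree at most $\ell-2$ that depends on $u$ and continuously on $\sigma$.

The function $\int_0^1f(t+\sigma)\,d\sigma$ is Lipschitz, with derivative $f(t+1)-f(t)$ almost everywhere. By \eqref{eq:difference} with $\sigma=1$, it agrees on $I_u$ with a polynomial of degree at most $\ell-1$, up to $O(\rho^\eps e^{-\delta_1u})$. Integrating \eqref{eq:difference} over $\sigma$ shows that the same is true of $f$. Call the approximating polynomial $q_u$.

The intervals $I_u$ and $I_{u+1}$ share an interval of length $1$, on which $q_{u+1}-q_u$ is $O(\rho^\eps e^{-\delta_1u})$. Hence
\[
|q_{u+1}(t)-q_u(t)|\ll\rho^\eps e^{-\delta_1u}(1+|t-\log\rho-u|)^n\qquad(t\in\R).
\]
So $q_{u_0+j}$ converges as $j\to\infty$ to a polynomial $q$, and
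\[
|f(\log\rho+u)-q(\log\rho+u)|\ll\rho^\eps e^{-\delta_1u}\qquad(u\ge u_0).
\]

For $0\le u\le u_0+2$, the bound \eqref{eq:crude} gives $f(\log\rho+u)\ll\hgt(\Lambda)^{nm+1}\rho^\eps e^{\eps u_0}$. The same bound then holds for $q$ on $I_{u_0}$. On the rest of this range it holds for $q$ with an extra factor $(1+u_0)^n$. Since $e^{\delta_1u_0}=\hgt(\Lambda)$ and $nm+3\le n^3$, we obtain
\[
|f(\log\rho+u)-q(\log\rho+u)|\ll\hgt(\Lambda)^{n^3}\rho^\eps e^{-\delta_1u}\qquad(u\ge0).
\]
The ratio $\delta_1/\delta'$ is at least $n^{-O(1)}$ and does not depend on $A_0$. So $\delta_1\ge n^{-A_0\ell}$ if $A_0$ is a large enough absolute constant. This completes the induction, and with it the proof of Theorem~\ref{thm:main}. \qed

\subsubsection*{Proof of Corollary~\ref{cor:irred}.}
Here $q_P$ is the constant $C_P$, and it suffices to show that $C_P\gg\rho^{-\eps}$. Let $K=\Q(\alpha)$ for a root $\alpha$ of $P$. Shah's formula \cite[Theorem~5.1]{Sh} expresses $C_P$ as a sum of positive terms over the orders containing $\mathcal O=\Z[\alpha]$. The term for $\mathcal O$ gives
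\[
C_P\gg|\mathrm{Pic}\,\mathcal O|\,R_{\mathcal O}\big/\bigl(w_{\mathcal O}\sqrt{|\disc P|}\bigr),
\]
where $R_{\mathcal O}$ is the regulator and $w_{\mathcal O}$ is the number of roots of unity. By the class number formula for orders, the right side is
\[
\gg\operatorname{Res}_{s=1}\zeta_K(s)\prod_{p\mid\disc P}(1-1/p)^n .
\]
This is $\gg\rho^{-\eps}$ by the Brauer--Siegel theorem, since $|\disc P|\ll\rho^{2m}$. \qed

\appendix

\section{A lemma on ideals of $\Z[x]/(P)$}\label{app:ideals}

We prove Lemma~\ref{lem:ideals}, using the normal form of Szekeres \cite{Sz} for ideals of $\Z[x]$. The function $a$ is multiplicative, so we begin with prime powers.

Let $I\subset\Z[x]$ be an ideal of $p$-power index containing $P$. Let $I_j$ consist of its elements of degree at most $j$, and let $q_j>0$ generate their coefficients of $x^j$. Then $q_n=1$ and $q_{j-1}/q_j=p^{b_j}$ with $b_j\ge0$. The index of $I$ is $p^{\sum jb_j}$.

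If $g_j\in I_j$ has leading coefficient $q_j$, then $p^{b_j}g_j-xg_{j-1}\in I_{j-1}$. By induction, $I_j\subset q_j\Z[x]$ and $g_j=q_jf_j$ with $f_j$ monic. Moreover
\[
f_j=xf_{j-1}-\sum_{i<j}c_i\,(q_i/q_{j-1})f_i ,
\]
and after changing $g_j$ by an element of $I_{j-1}$ we may take $0\le c_i<p^{b_j}$. Given the type $b=(b_1,\dots,b_n)$, there are thus at most $p^{jb_j}$ choices at step $j$, and these choices determine $I$. Let $\vartheta(b)$ be the number of ideals of type $b$ containing $P$, divided by their index.

The remainder of $P$ on division by $f_j$, multiplied by $q_j$, lies in $I_{j-1}$. Hence
\begin{equation}\label{eq:divides}
f_j\text{ divides }P\text{ modulo }p^{b_j}.
\end{equation}
The coefficient of $x^{j-1}$ in this remainder is the coefficient of $x^{-1}$ in the expansion of $P/f_j$ at infinity. Write $f_j=F-c_{j-1}f_{j-1}$, so that $P/f_j=\sum_{k\ge0}c_{j-1}^k\,Pf_{j-1}^k/F^{k+1}$. The $k$-th term has leading term $c_{j-1}^kx^{n-j-k}$. So the coefficient in question is a monic integral polynomial in $c_{j-1}$ of degree $n-j+1$.

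If such a polynomial vanishes modulo $p^{b_j}$, then $v_p(c_{j-1}-\alpha)\ge b_j/n$ for one of its roots $\alpha\in\overline\Q_p$. This confines $c_{j-1}$ to at most $n$ classes modulo $p^{\lceil b_j/n\rceil}$. Therefore
\begin{equation}\label{eq:theta}
\vartheta(b)\le\prod_{j:\,b_j>0}n\,p^{-\lceil b_j/n\rceil}.
\end{equation}

We now sum over types.
\begin{itemize}
\item The types with at least two nonzero entries contribute $O(p^{-2})$, by \eqref{eq:theta}.
\item Suppose that $b_j$ is the only nonzero entry. Then $f_j$ runs over the monic polynomials of degree $j$ modulo $p^{b_j}$. If $j\ge2$, then \eqref{eq:divides} read modulo $p$ gives $\vartheta(b)\le2^np^{-2}$. Together with \eqref{eq:theta}, this shows that these types also contribute $O(p^{-2})$.
\item If $b_1$ is the only nonzero entry, then $\vartheta(b)$ is at most the proportion of residues modulo $p^{b_1}$ that are roots of $P$. The sum over $b_1\ge1$ is at most
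\[
\int_{\Z_p}v_p(P(y))\,dy=\sum_{P(\alpha)=0}\int_{\Z_p}v_p(y-\alpha)\,dy\le\frac n{p-1}.
\]
Here the roots are counted with multiplicity, and the last step replaces $\alpha$ by a nearest point of $\Z_p$.
\end{itemize}
Thus $\sum_ka(p^k)p^{-k}\le1+n/p+O(p^{-2})$, and by Mertens' theorem
\begin{equation}\label{eq:harmonic}
\sum_{d\le t}a(d)/d\ll(\log t)^n\qquad(t\ge2).
\end{equation}

There are at most $(k+1)^n$ types of index $p^k$, and each has some $b_j\ge k/n^2$. So \eqref{eq:theta} gives $a(p^k)\ll k^np^{k-\lceil k/n^3\rceil}$ for $k\ge1$. It follows that
\[
\sum_{p^k\le y}a(p^k)\log p^k\ll y .
\]
Indeed, for $k\le n^3$ this is Chebyshev's bound. For $k>n^3$ it holds because $\sum k^{n+1}p^{-\lceil k/n^3\rceil}\log p$ converges.

We finish with the usual device for nonnegative multiplicative functions. Writing $\log t=\log(t/d)+\sum_{p^k\|d}\log p^k$, we get
\[
\log t\sum_{d\le t}a(d)\le t\sum_{d\le t}\frac{a(d)}d+\sum_{d\le t}a(d)\sum_{p^k\le t/d}a(p^k)\log p^k\ll t\sum_{d\le t}\frac{a(d)}d .
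\]
With \eqref{eq:harmonic}, this proves the lemma. \qed

\begin{thebibliography}{LMWY}

\bibitem[Ar]{Ar} J. Arthur, A trace formula for reductive groups I, Duke Math. J. 45 (1978).

\bibitem[BH]{BH} T. B\'enard and W. He, Multislicing and effective equidistribution for random walks on some homogeneous spaces, arXiv:2409.03300.

\bibitem[BO]{BO} Y. Benoist and H. Oh, Effective equidistribution of $S$-integral points on symmetric varieties, Ann. Inst. Fourier 62 (2012).

\bibitem[BGS]{BGS} T. Browning, F. Gundlach and W. Sawin, Counting matrices with given characteristic polynomial, arXiv:2610.18226.

\bibitem[BG]{BG} Yu. Brudnyi and M. Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973).

\bibitem[CD]{CD} L. Cai and T. Deng, Distributions of integral points and Dedekind zeta values, arXiv:2512.16462.

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup and R. Howe, Almost $L^2$ matrix coefficients, J. reine angew. Math. 387 (1988).

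\bibitem[DRS]{DRS} W. Duke, Z. Rudnick and P. Sarnak, Density of integer points on affine homogeneous varieties, Duke Math. J. 71 (1993).

\bibitem[ELMV]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, Distribution of periodic torus orbits and Duke's theorem for cubic fields, Ann. of Math. 173 (2011).

\bibitem[EMS]{EMS} A. Eskin, S. Mozes and N. Shah, Unipotent flows and counting lattice points on homogeneous varieties, Ann. of Math. 143 (1996).

\bibitem[Ha]{Ha} P. Habegger, Counting integral matrices with given cubic characteristic polynomial, arXiv:2610.34973.

\bibitem[HOS]{HOS} P. Habegger, A. Ostafe and I. E. Shparlinski, Integer matrices with a given characteristic polynomial and multiplicative dependence of matrices, arXiv:2203.03880.

\bibitem[HT]{HT} R. Howe and E.-C. Tan, \emph{Non-abelian harmonic analysis}, Springer, 1992.

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).

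\bibitem[La]{La} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.

\bibitem[Li]{Li} Z. Lin, Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups, arXiv:2511.15696.

\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, Effective equidistribution for some one parameter unipotent flows, Ann. of Math. 204 (2026).

\bibitem[LMWY]{LMWY} E. Lindenstrauss, A. Mohammadi, Z. Wang and L. Yang, Effective equidistribution in rank 2 homogeneous spaces and values of quadratic forms, preprint, 2025.

\bibitem[LSZ]{LSZ} C. Luo, X. Song and Y. Zeng, Invariant flags and integral matrices with prescribed characteristic polynomial, arXiv:2611.23031.

\bibitem[Sa]{Sa} P. Sarkar, Effective equidistribution of translates of tori in arithmetic homogeneous spaces and applications, arXiv:2506.06948.

\bibitem[Sh]{Sh} N. A. Shah, Counting integral matrices with a given characteristic polynomial, Sankhy\=a Ser. A 62 (2000); arXiv:math/0002179.

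\bibitem[SZ]{SZ} U. Shapira and C. Zheng, Limiting distributions of translates of divergent diagonal orbits, Compositio Math. 155 (2019).

\bibitem[Sz]{Sz} G. Szekeres, A canonical basis for the ideals of a polynomial domain, Amer. Math. Monthly 59 (1952).

\bibitem[Ve]{Ve} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, Ann. of Math. 172 (2010).

\bibitem[We]{We} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

\bibitem[Zh]{Zh} R. Zhang, Limiting distribution of translates of the orbit of a maximal $\Q$-torus from identity on $\SL(N,\R)/\SL(N,\Z)$, arXiv:1804.00226.

\end{thebibliography}

\end{document}
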